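# Strongly homogeneous Cantor sets in 3-space are tame

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Cantor set in ℝⁿ is *strongly homogeneous* if each of its self-homeomorphisms extends to a homeomorphism of ℝⁿ. In 1979 Daverman constructed wild Cantor sets with this property in every dimension n ≥ 5. We prove that there are none in dimension 3. Moreover, a generic self-homeomorphism of a wild Cantor set in ℝ³ does not extend even to an embedding of a neighbourhood. The proof rests on a new criterion for tameness in terms of the genus of the surfaces that cut out clopen subsets.

## 1. Introduction

A Cantor set C ⊂ ℝⁿ is *tame* if some homeomorphism of ℝⁿ carries it into a line, and *wild* otherwise.

### Previous results

It is classical that tame Cantor sets are strongly homogeneous (see [Ge] for a recent proof), and that every Cantor set in the plane is tame. Daverman [Da] constructed wild strongly homogeneous Cantor sets in all dimensions n ≥ 5. This left the following question, stated by D. G. Wright in the problem list [WGT]. See also the survey [GR1].

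> Is every strongly homogeneous Cantor set in ℝ³ tame?

In dimension 3, the extendable homeomorphisms have been analysed for particular constructions. Sher's theorem [Sh] constrains them for Antoine necklaces. Shilepsky [Shi] and Garity, Repovš and Željko [GRŽ] built Cantor sets for which only the identity extends. Garity and Repovš realized every finitely generated abelian group [GR2] and every finitely generated free group [GR3] as the group of extendable homeomorphisms. To my knowledge, it was not known whether an arbitrary wild Cantor set in ℝ³ has even one non-extendable self-homeomorphism.

### New results

**Theorem A.** *A Cantor set in ℝ³ is strongly homogeneous if and only if it is tame.*

We prove a stronger statement, which is both local and generic. Give Homeo(C) the uniform topology, in which it is a Polish group.

**Theorem B.** *Let C ⊂ ℝ³ be a Cantor set. Every f in some comeagre subset of Homeo(C) has the following property. If U is any wild clopen subset of C, then f|U does not extend to a topological embedding of a neighbourhood of U into ℝ³.*

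The geometric input involves no symmetry. Let Z ⊂ ℝ³ be closed and totally disconnected. Its compact, relatively open subsets form a basis for its topology. For such a subset A, define the *cut genus* γ_Z(A) to be the least total genus of ∂R, where R ranges over the compact PL 3-submanifolds of ℝ³ with

R ∩ Z = A and ∂R ∩ Z = ∅.

Here R need not be connected, and the total genus of a surface is the sum of the genera of its components. Such an R exists in every neighbourhood of A: take a regular neighbourhood of the union of the simplices that meet A in a fine triangulation.

Say that Z has *bounded cut genus* if for each compact open U ⊂ Z there is an integer b with γ_Z(A) ≤ b for all compact open A ⊂ U.

**Theorem C.** *If Z has bounded cut genus, then every point of Z is enclosed by a PL 2-sphere in ℝ³ − Z.*

This also restricts much smaller groups of symmetries.

**Corollary D.** *Let C ⊂ S³ be a Cantor set. Suppose the homeomorphisms of the pair (S³, C) have finitely many orbits on the clopen subsets of C. Then any two points of C are separated by a 2-sphere in S³ − C.*

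In particular, if S³ − C is irreducible, the extendable homeomorphisms are not dense in Homeo(C). The question in dimension 4 is not addressed here.

### Method

The reduction step parallels Myers's work on covering translations of contractible open 3-manifolds [My], which builds on Brin–Thickstun [BT] and Wright [Wr]. Myers fixes a compact set J and completely compresses an exhaustion in the complement of J. He then shows that the resulting *end reduction* is too rigid to be preserved by the symmetry in question.

Here the exterior of a small cube plays the role of J. We discard the ends that spheres split off from it and completely compress in what remains (§3). Symmetries that barely move J give bounded cut genus (§6), and the reduced object cannot have bounded cut genus unless it is empty. There are two steps in the proof of this last fact.

1. With k surfaces of bounded genus one can cut out 2ᵏ pieces of total complexity O(k). So most pieces are bounded by tori (§4).
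2. Three suitably nested tori cannot be crossed essentially by an annulus. So a surface that crosses many such triples has large genus (§5).

The second step transports null-homotopies from one layer to the next, and in this resembles the ratchet lemmas of [Wr, My]. No theorem from those papers is assumed. The Euler characteristic estimates are in the spirit of Thurston [Th], and the category argument is modelled on the open mapping principle of Effros [Ef]. Pardon's use of incompressible surfaces against p-adic actions [Pa] was a further motivation.

## 2. Preliminaries

Surfaces, discs and balls are PL. A *surface* is closed and may be disconnected or empty, and g(F) denotes its total genus. A *region* is a compact PL 3-submanifold of ℝ³, possibly disconnected or empty.

A connected surface in ℝ³ is orientable and bounds a unique region. It *encloses* the interior points of that region. For a surface F and x ∉ F, let w_F(x) ∈ ℤ/2 be the number of components of F that enclose x. This is the mod 2 winding number of F about x, and it is locally constant off F. For a region R, the function w_{∂R} is the indicator function of R.

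A simple closed curve on F is *essential* if it bounds no disc in F. A *compressing disc* for F is a disc D such that D ∩ F = ∂D is essential in F. A surface in an open set Y is *incompressible in Y* if it has no compressing disc in Y. With this convention, a union of spheres is incompressible.

We use four classical results.

* **Alexander's theorem** [Mo]. A PL 2-sphere in S³ bounds a ball on each side.
* **A consequence of the loop theorem** [He]. A surface in ℝ³ with a component of positive genus has a compressing disc.
* **Moise's approximation theorem** [Mo]. A topological embedding of an open subset of ℝ³ into ℝ³ can be uniformly approximated by PL embeddings.
* **Bing's criterion** [Bi2]. A Cantor set in ℝ³ is tame if and only if, for every ε > 0, it is covered by the interiors of finitely many disjoint balls of diameter less than ε.

Let D be a disc with D ∩ F = ∂D. *Surgery* on F along D replaces a thin annulus about ∂D by two parallel copies of D. Surgery does not increase g(F). It changes w_F only in a thin neighbourhood of D.

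**Lemma 1.** *Let F and S be surfaces in an open set Y ⊂ ℝ³, with S incompressible in Y. There is a surface F′ ⊂ Y, transverse to S, such that*

1. *g(F′) ≤ g(F), and w_{F′} = w_F on ℝ³ − Y;*
2. *every curve of F′ ∩ S is essential in both F′ and S;*
3. *F′ coincides with F outside a prescribed neighbourhood of S.*

*In particular, the sphere components of F′ miss S.*

*Proof.* Make F transverse to S by a small isotopy near S. If an intersection curve bounds a disc in S, do surgery on F along an innermost such disc. This lowers the number of intersection curves. After finitely many steps we have a surface F′ satisfying (1) and (3), with all intersection curves essential in S. If one of these curves bounded a disc in F′, an innermost such disc would be a compressing disc for S in Y. ∎

We will use Bing's criterion in the following familiar form.

**Lemma 2.** *Let C ⊂ ℝ³ be a Cantor set. If each point of C is enclosed by spheres in ℝ³ − C of arbitrarily small diameter, then C is tame.*

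*Proof.* Cover C by disjoint open sets O₁, …, O_s of diameter less than ε. Each C ∩ O_i is compact. So there are finitely many spheres in O_i − C such that every point of C ∩ O_i is enclosed by one of them.

Take these spheres one at a time. By Lemma 1 with Y = O_i − C, replace each by a union of spheres that is disjoint from those already chosen and has the same winding numbers on C. Doing this for all i gives finitely many disjoint spheres of diameter less than ε, and each point of C is enclosed by at least one. The balls they bound have diameter less than ε, and any two are nested or disjoint. The maximal balls satisfy Bing's criterion. ∎

## 3. Reduction and complete compression

Let Z ⊂ ℝ³ be closed and totally disconnected. Put

E = {z ∈ Z : no sphere in ℝ³ − Z encloses z}, X = ℝ³ − E.

The set E is closed. Theorem C says that E is empty when Z has bounded cut genus.

**Lemma 3.** *No sphere in X encloses a point of E. In particular, E has no isolated points. If Z has bounded cut genus, then so does E.*

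*Proof.* Suppose a sphere Σ ⊂ X encloses e ∈ E. The compact set Σ ∩ Z lies in Z − E. It is therefore covered by the interiors of balls B₁, …, B_m whose boundaries miss Z. These balls miss E, by the definition of E.

Apply Lemma 1 to F = Σ and S = ∂B₁ in X, using a neighbourhood of ∂B₁ that misses Z. We get a union of spheres disjoint from ∂B₁, one of which, say Σ′, encloses e. Since e ∉ B₁, the sphere Σ′ lies outside B₁. Hence Σ′ ∩ Z is covered by the interiors of B₂, …, B_m. After m such steps we have a sphere in ℝ³ − Z enclosing e, a contradiction.

An isolated point of E would be enclosed by a small sphere in X, so there is none.

Finally, a compact open U ⊂ E lies in a compact open U′ ⊂ Z. Every compact open A ⊂ U has the form A′ ∩ E with A′ ⊂ U′ compact open in Z, and γ_E(A) ≤ γ_Z(A′). ∎

Lemma 3 has two consequences that we use repeatedly.

**(S)** Deleting the sphere components of a surface F ⊂ X does not change w_F on E.

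**(T)** A torus in X that encloses a point of E is incompressible in X. Otherwise surgery would give a sphere in X enclosing the same point.

From here to the end of §5, the regions denoted by R or V have boundary in X. Call such a region *reduced* if its boundary is incompressible in X and has no sphere components. Define

$$\mu(R)=\sum_{P}\max\{0,\ g(\partial P)-1\},$$

where P runs over the components of R.

**Lemma 4 (complete compression).** *Let V be a reduced region, or let V = ℝ³. Let R ⊂ int V be a region. There is a reduced region R′ ⊂ int V such that R′ ∩ E = R ∩ E and μ(R′) ≤ μ(R). Points of E in different components of R lie in different components of R′.*

*Proof.* We use two moves.

*(a) Removing a sphere.* Let Σ be a sphere component of ∂R, bounding the ball B. By Lemma 3, B ⊂ X. No component of ∂V lies in B, since otherwise the loop theorem would give a compressing disc for ∂V in int B. Hence B ⊂ int V.

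If the component of R containing Σ lies outside Σ, replace R by R ∪ B. Otherwise delete all components of R that lie in B. Either operation lowers the number of boundary components and does not increase μ.

*(b) Compressing.* Suppose ∂R has a compressing disc D ⊂ X. We first arrange that D ⊂ int V. Make D transverse to ∂V. If they meet, an intersection curve innermost on D bounds a disc in ∂V, by incompressibility. So some intersection curve c bounds a disc Δ ⊂ ∂V whose interior misses D. Replace the subdisc of D bounded by c with Δ, and push it off ∂V. This lowers the number of intersection curves, and we repeat until there are none.

If D ⊂ R, remove a thin neighbourhood of D from R. Otherwise add a thin neighbourhood of D to R. Only one component P of R changes, and its boundary changes by surgery. So P is replaced by one or two components whose boundary genera sum to at most g(∂P). Thus μ does not increase.

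Neither move changes R ∩ E or joins points of E that were in different components. Consider the sum of the squares of the genera of the components of ∂R. Move (b) lowers it. Move (a) does not raise it and lowers the number of boundary components. So the process stops, and the final region is reduced. ∎

## 4. Bounded cut genus produces tori

**Lemma 5.** *Let V and R ⊂ int V be reduced regions, and let F ⊂ X be a surface with g(F) ≤ b. There is a reduced region R′ ⊂ int V with*

R′ ∩ E = R ∩ E and μ(R′) ≤ μ(R) + 2b,

*such that any two points of E in one component of R′ lie in one component of R and have the same value of w_F.*

*Proof.* We begin with a formula for μ. Let Q be a region with no sphere boundary components. Let p, q and s be the numbers of components of Q, of S³ − Q and of ∂Q. Every connected surface separates S³, so the graph dual to ∂Q is a tree, and s = p + q − 1. Therefore

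$$\mu(Q)=g(\partial Q)-p=s-\tfrac12\chi(\partial Q)-p=q-1-\tfrac12\chi(\partial Q).\tag{1}$$

By Lemma 1 and (S), we may assume that F has no sphere components and meets ∂R transversely in curves essential in both surfaces. Cutting F or ∂R along these curves gives no discs or spheres, so every piece has χ ≤ 0. In particular, χ(F ∩ R) ≥ χ(F).

Let R₁ be obtained from R by deleting a thin open product neighbourhood of F that misses E. Then ∂R₁ is assembled, along circles, from the pieces of ∂R and two copies of F ∩ R. So ∂R₁ has no sphere components, and

χ(∂R₁) = χ(∂R) + 2χ(F ∩ R) ≥ χ(∂R) + 2χ(F).

Let c be the number of components of F. The set S³ − R₁ is the union of S³ − R with the neighbourhood of F. It therefore has at most c more components than S³ − R. Formula (1) gives

μ(R₁) ≤ μ(R) + c − χ(F) = μ(R) + 2g(F) − c ≤ μ(R) + 2b.

Since R₁ misses F, the function w_F is constant on each component of R₁. Now apply Lemma 4 to R₁. ∎

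A *block* is a region that meets E and whose boundary is a single torus in X. A block is connected, and it is reduced by (T).

**Lemma 6.** *Suppose E has bounded cut genus. Let V be a reduced region that meets E. For every n ≥ 1 and δ > 0, the interior of V contains n disjoint blocks, each meeting E in a set of diameter less than δ.*

*Proof.* The set U = V ∩ E is compact and open in E. By Lemma 3 it is a Cantor set, and we identify it with {0,1}^ℕ. Let b bound the cut genus of its clopen subsets. For each j there is a surface F_j ⊂ X with g(F_j) ≤ b whose winding number on U is the j-th coordinate.

By Lemma 4 there is a reduced region R₀ ⊂ int V with R₀ ∩ E = U. Apply Lemma 5 successively with F₁, …, F_k. We get a reduced region R_k ⊂ int V with

R_k ∩ E = U and μ(R_k) ≤ μ(R₀) + 2bk.

Points of U in one component of R_k agree in their first k coordinates. So at least 2ᵏ components meet E.

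At most μ(R₀) + 2bk components P have g(∂P) ≥ 2. Every other component is bounded by a single torus, because there are no boundary spheres. Thus at least

2ᵏ − μ(R₀) − 2bk

components are blocks. For large k this number is at least n, and every subset of U on which the first k coordinates are constant has diameter less than δ. ∎

## 5. Nested tori force large genus

**Lemma 7.** *Suppose E has bounded cut genus. For every block V there are a ball B and a block V′ with V′ ⊂ int B and B ⊂ int V.*

The sphere ∂B is allowed to meet E.

*Proof.* The compact set V ∩ E lies in int V. By Lemma 6 with δ small, there is a block V′ ⊂ int V such that A = V′ ∩ E lies in the interior of a cube Q ⊂ int V. Put Y = int V − A. Note that V′ ∩ Y ⊂ X. We find a sphere Σ ⊂ int V that encloses V′.

Suppose first that ∂V′ has a compressing disc D in Y. By (T), D does not lie in V′, so its interior is outside V′. The boundary of a thin regular neighbourhood of V′ ∪ D is the required sphere.

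Suppose instead that ∂V′ is incompressible in Y. Fix a ∈ A, and apply Lemma 1 to ∂Q and ∂V′ in Y. We get a union of spheres in Y − ∂V′, one of which, Σ, encloses a. If Σ lay in V′, it would lie in X, contrary to Lemma 3. So Σ misses V′. Since V′ is connected and contains a, the sphere Σ encloses V′.

In both cases the ball B bounded by Σ lies in int V, because ℝ³ − int V is connected and unbounded. ∎

Call a triple of blocks (V₀, V₁, V₂) a *barrier* if there are balls B₀ and B₁ with

V₀ ⊃ B₀ ⊃ V₁ ⊃ B₁ ⊃ V₂,

each set lying in the interior of the one before it. Write T_j = ∂V_j.

**Lemma 8.** *Let (V₀, V₁, V₂) be a barrier. Let F be a surface that meets T₀ ∪ T₁ ∪ T₂ transversely, in curves essential both in F and in the tori. Then no annulus component of F ∩ V₀ meets V₂.*

*Proof.* Suppose an annulus component H meets V₂. Since ∂H ⊂ T₀, it meets all three tori. The intersection curves are essential in F, so they are parallel to the core of H and cut H into consecutive annuli. Reading from one end of H, we find among these

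* an annulus in V₀ − int V₁ joining a curve c₀ ⊂ T₀ to a curve c₁ ⊂ T₁, and
* an annulus in V₁ − int V₂ joining a curve c₁′ ⊂ T₁ to a curve c₂ ⊂ T₂.

The curve c₀ lies in the ball S³ − int B₀, which misses V₁. Hence c₁ is null-homotopic in S³ − int V₁. The curve c₂ lies in the ball B₁ ⊂ V₁. Hence c₁′ is null-homotopic in V₁.

The curves c₁ and c₁′ are essential on the torus T₁, and they are equal or disjoint. So, up to sign, they represent the same nonzero class in H₁(T₁). This class lies in the kernel of

H₁(T₁) → H₁(V₁) ⊕ H₁(S³ − int V₁).

That map is injective by the Mayer–Vietoris sequence, since H₂(S³) = 0. This is a contradiction. ∎

**Proof of Theorem C.** Suppose E is nonempty. By Lemma 3 it has bounded cut genus. By Lemma 4 there is a reduced region V that meets E. Let b bound γ_E on the clopen subsets of V ∩ E, and put n = 2b + 1.

By Lemma 6, V contains disjoint blocks V₀¹, …, V₀ⁿ. Applying Lemma 7 twice extends each of them to a barrier (V₀ⁱ, V₁ⁱ, V₂ⁱ). Since E has no isolated points, we can choose distinct points x_i, y_i ∈ V₂ⁱ ∩ E. Choose a clopen subset of V ∩ E that contains every x_i and no y_i. It gives a surface F ⊂ X with

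g(F) ≤ b and w_F(x_i) ≠ w_F(y_i) for all i.

The 3n boundary tori of the barriers are disjoint, and they are incompressible in X by (T). By Lemma 1 and (S), we may assume that F has no sphere components and meets these tori transversely, in curves essential both in F and in the tori.

Cut F along its intersections with the tori ∂V₀ⁱ. Every piece has χ ≤ 0. A piece that is not an annulus is either a whole torus component of F or has χ < 0. So a component of F of genus h contributes at most max{1, 2h − 2} ≤ 2h pieces that are not annuli. In total, at most 2b pieces are not annuli.

On the other hand, V₂ⁱ is connected and w_F(x_i) ≠ w_F(y_i), so F meets V₂ⁱ. By Lemma 8, a piece that meets V₂ⁱ is not an annulus. This piece lies in V₀ⁱ, so different values of i give different pieces. Hence at least 2b + 1 pieces are not annuli, a contradiction. ∎

## 6. From symmetry to bounded cut genus

**Lemma 9.** *Let Z ⊂ ℝ³ be closed and totally disconnected. Let R be a region, and let h be a topological embedding of a neighbourhood of R into ℝ³ with h(∂R) ∩ Z = ∅. Then γ_Z(h(R) ∩ Z) ≤ g(∂R).*

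*Proof.* By Moise's theorem, approximate h by a PL embedding h′ so closely that the straight-line homotopy from h|∂R to h′|∂R misses Z. The two maps of ∂R then have the same mod 2 winding number about each point of Z. Hence h′(R) ∩ Z = h(R) ∩ Z, and the region h′(R) gives the bound. ∎

Let C ⊂ ℝ³ be a Cantor set and U ⊂ C a nonempty clopen subset. Let Ext(U) be the set of f ∈ Homeo(C) such that f|U extends to an embedding of a neighbourhood of U into ℝ³.

Let 𝒫 be a finite partition of U into nonempty clopen sets. The *𝒫-type* of a clopen set A ⊂ U records, for each P ∈ 𝒫, whether A ∩ P is empty, equal to P, or neither. There are finitely many types. Any two nonempty clopen subsets of U are homeomorphic. So if A and A′ have the same type, some homeomorphism of C carries A to A′, preserves each member of 𝒫, and fixes C − U pointwise.

**Lemma 10.** *Suppose Ext(U) is not meagre. Then U has a compact neighbourhood N with the following property. For every ε > 0 there is a finite clopen partition 𝒫 of U such that, whenever A and A′ have the same 𝒫-type, some embedding h: N → ℝ³ satisfies*

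h(U) = U, h(A) = A′, and |h(x) − x| < ε for all x ∈ N.

*Proof.* The set U has a countable base of compact neighbourhoods. So for one of them, L, the set of f such that f|U extends to an embedding of L is not meagre. Choose a compact neighbourhood N ⊂ int L of U. We may assume that ε is so small that the closed ε-neighbourhood of N lies in L.

Let Emb(L) be the space of embeddings L → ℝ³ with the supremum metric. It is separable. For e ∈ Emb(L), put

η(e) = min{ |e(y) − e(x)| : x ∈ N, |y − x| = ε } > 0,

and let 𝒲(e) be the open ball of radius η(e)/2 about e in Emb(L).

*Claim. If e₁, e₂ ∈ 𝒲(e), then e₁⁻¹e₂ is defined on N and moves each point by less than ε.*

Fix x ∈ N. On the sphere |y − x| = ε, the maps y ↦ e₁(y) − e₂(x) and y ↦ e(y) − e(x) differ by less than η(e). They are therefore homotopic in ℝ³ − {0}. The second has degree ±1, because e is an embedding. So the first has a zero inside the sphere. That is, e₁(y) = e₂(x) for some y with |y − x| < ε. This proves the claim.

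Countably many of the sets 𝒲(e) cover Emb(L). For one of them, 𝒲, the set

𝒮 = { f ∈ Homeo(C) : f|U extends to a member of 𝒲 }

is not meagre. Hence 𝒮 is dense in some nonempty open set 𝒪 ⊂ Homeo(C). Fix f₁ ∈ 𝒮 ∩ 𝒪, and let e₁ ∈ 𝒲 extend f₁|U. Choose 𝒫 so fine that f₁φ ∈ 𝒪 whenever φ ∈ Homeo(C) preserves each member of 𝒫 and fixes C − U pointwise.

Let A and A′ have the same type, and choose such a φ with φ(A) = A′. The set

{ f ∈ 𝒪 : f(A) = f₁(A′) and f(U) = f₁(U) }

contains f₁φ. It is open, because A and U are clopen. So it contains some f₂ ∈ 𝒮. Let e₂ ∈ 𝒲 extend f₂|U. By the claim, h = e₁⁻¹e₂|N has the required properties. ∎

**Proof of Theorem B.** There are only countably many clopen subsets of C. It therefore suffices to show that U is tame whenever Ext(U) is not meagre.

Let p ∈ U, and let O be any open cube containing p. Then O is PL homeomorphic to ℝ³, and Z = U ∩ O is closed in O. We show that Z has bounded cut genus, computed in O.

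Let K ⊂ Z be compact and open. Its clopen subsets are clopen in U. Choose ε > 0 so that the closed 2ε-neighbourhood of K lies in O, and take N and 𝒫 from Lemma 10. Let A₁, …, A_r ⊂ K represent all the 𝒫-types of clopen subsets of K. Choose regions R_i ⊂ int N, within the ε-neighbourhood of K, with

R_i ∩ U = A_i and ∂R_i ∩ U = ∅.

Any clopen A ⊂ K has the type of some A_i. Lemma 10 gives an embedding h of N that moves points by less than ε, with h(U) = U and h(A_i) = A. Then

h(R_i) ⊂ O, h(R_i) ∩ Z = A, h(∂R_i) ∩ Z = ∅.

By Lemma 9, applied in O, we have γ_Z(A) ≤ max_i g(∂R_i). This bound does not depend on A.

By Theorem C, some sphere in O − U encloses p. Since p and O were arbitrary, U is tame by Lemma 2. ∎

**Proof of Theorem A.** Tame Cantor sets are strongly homogeneous, as recalled in §1. If C is wild, apply Theorem B with U = C. By Baire's theorem, some self-homeomorphism of C does not extend to ℝ³. ∎

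**Proof of Corollary D.** Let A₁, …, A_r represent the orbits of clopen sets. Deleting a point of S³ − C, we may regard C as lying in ℝ³. Choose regions R_i with R_i ∩ C = A_i and ∂R_i ∩ C = ∅.

Fix p ∈ C, and consider the closed subset Z = C − {p} of S³ − {p} ≅ ℝ³. A compact open A ⊂ Z is clopen in C. So A = h(A_i) for some i and some homeomorphism h of (S³, C). Since h(R_i) ∩ C = A, the set h(R_i) misses p. Lemma 9 gives γ_Z(A) ≤ g(∂R_i). Thus Z has bounded cut genus. By Theorem C, each point of C − {p} is separated from p by a sphere in S³ − C. ∎

## 7. Complements

**Non-extendable homeomorphisms of every conjugacy type.** Let C ⊂ ℝ³ be wild. By Theorem B, the homeomorphisms of C that extend to ℝ³ form a meagre subgroup, which therefore has uncountable index. The group Homeo(C) is simple [An], so each nontrivial conjugacy class generates it. Hence every nontrivial conjugacy class contains a non-extendable element. For example, every wild Cantor set in ℝ³ has a non-extendable involution.

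**Other 3-manifolds.** Let C be a Cantor set in a 3-manifold M without boundary, and suppose every self-homeomorphism of C extends to M. Cover C by finitely many disjoint open sets, each lying in a chart. Their union Ω embeds in ℝ³. Every homeomorphism of (M, C) carries some neighbourhood of C into Ω. By Theorem B, the image of C in ℝ³ is tame. So C is covered by the interiors of finitely many disjoint, arbitrarily small 3-cells in M. Thus the tameness conclusion of Theorem A holds in every 3-manifold.

**Why one must work in small cubes.** Separation by spheres in the whole of S³ does not imply tameness. Bing's Cantor set, obtained from an unknotted solid torus by iterated Bing doubling [Bi1], is wild. Yet every stage of its construction is an unlink, so any two of its points are separated by a sphere in its complement. This is why, as in [My], the reduction is carried out relative to a fixed compact set.
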